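\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newenvironment{pf}[1][Proof]{\medskip\noindent{\bf #1:} }{ $\diamond$\medskip}
\newcommand\R{{\mathbb R}}
\newcommand\ep{\epsilon}
\newcommand\vt{\vartheta}
\newcommand\TT{{\mathcal T}}
\newcommand\SSS{{\mathcal S}}

\begin{document}

\title{Moebius rigidity for almost hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that there is a constant $b_0>1$, independent of the dimension, with the following property. If $X$ is a complete, simply connected manifold with sectional curvatures $-b_0^2\le K\le-1$ and $Y$ is any proper, geodesically complete CAT(-1) space, then the circumcenter extension of every Moebius homeomorphism $\partial X\to\partial Y$ is an isometry of $X$ onto $Y$. No group action and no bound on derivatives of the curvature is assumed. Marked length spectrum rigidity follows for closed manifolds in this range of curvatures. For two $n$-manifolds with $-b^2\le K\le-1$ and $b$ arbitrary, we lower the additive distortion of the circumcenter extension to $(1-\frac1b)\log\frac{2n}{n+1}$.
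\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The boundary at infinity of a CAT(-1) space $X$ carries a cross-ratio, given in terms of the visual metric $\rho_x$ at any point $x$ by
$$
[\xi,\xi',\zeta,\zeta']=\frac{\rho_x(\xi,\zeta)\rho_x(\xi',\zeta')}{\rho_x(\xi,\zeta')\rho_x(\xi',\zeta)}.
$$
Maps which preserve it are called {\it Moebius}. The Moebius rigidity problem asks whether every Moebius homeomorphism $f:\partial X\to\partial Y$ between boundaries of proper, geodesically complete CAT(-1) spaces comes from an isometry. Bourdon \cite{Bo96} proved this, even for Moebius embeddings, when $X$ is a rank one symmetric space whose largest sectional curvature is $-1$.

For general spaces, Biswas \cite{B15} extended $f$ to a $(1,\log2)$-quasi-isometry, which he identified in \cite{B24} with the {\it circumcenter extension} $\hat f$. The main theorem of \cite{B24} is that $\hat f$ is a $(1,(1-\frac1b)\log2)$-quasi-isometry when both spaces are manifolds with $-b^2\le K\le-1$. Incerti-Medici \cite{IM} obtained the constant $\log\frac43$ for surfaces. The preprint \cite{B17} states that for such manifolds $\hat f$ is $\sqrt b$-bi-Lipschitz, and \cite{B18a}, \cite{B18b} go on to obtain an isometry for compactly supported deformations of the metric and for surfaces. We do not use these three papers. In dimensions three and higher, none of these results gives rigidity under the hypothesis $-b^2\le K\le-1$ alone, for any $b>1$.

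We show that the additive constant can be taken to be zero on a whole interval of values of $b$, and that only one of the spaces need be a manifold. Manifolds are assumed to have dimension at least two.

\begin{theorem}\label{main}
There is an absolute constant $b_0>1$ such that the following holds. Let $X$ be a complete, simply connected Riemannian manifold with $-b_0^2\le K\le-1$, let $Y$ be a proper, geodesically complete CAT(-1) space, and let $f:\partial X\to\partial Y$ be a Moebius homeomorphism. Then $\hat f$ is an isometry of $X$ onto $Y$ with boundary map $f$.
\end{theorem}

The constant $b_0$ comes from a compactness argument, and we have no numerical value for it. One would like to have rigidity for every $b$, and we do not prove this. For large $b$ we have only the following refinement of the estimate in \cite{B24}.

\begin{theorem}\label{allb}
Let $X,Y$ be complete, simply connected $n$-manifolds with $-b^2\le K\le-1$, where $b\ge1$. Then the circumcenter extension of any Moebius homeomorphism $\partial X\to\partial Y$ is a $(1,(1-\frac1b)\log\frac{2n}{n+1})$-quasi-isometry.
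\end{theorem}

Theorem \ref{main} bears on the conjecture of Burns and Katok \cite{BK} that a closed negatively curved manifold is determined by its marked length spectrum. The conjecture is known for surfaces \cite{O90}, \cite{Cr}, when one of the metrics is locally symmetric \cite{Ha}, \cite{BCG}, and when one metric lies in a small neighbourhood of the other \cite{GL}. That neighbourhood depends on the metric, and can be taken in the $C^{3+\alpha}$ topology \cite{GBL}. Burago and Ivanov \cite{BI} proved the related boundary rigidity for regions $C^3$-close to hyperbolic ones. In the following statement the only hypotheses are curvature bounds.

\begin{cor}\label{mls}
Let $M$ be a closed manifold with $-b_0^2\le K\le-1$ and $M'$ a closed manifold with $K\le-1$. Any isomorphism $\pi_1(M)\to\pi_1(M')$ preserving the marked length spectrum is induced by an isometry.
\end{cor}

This applies in every dimension $n\ge4$ to sufficiently pinched Gromov--Thurston manifolds \cite{GT}, which admit no hyperbolic metric.

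To prove Theorem \ref{main} we measure the failure of $f$ to come from an isometry by a norm $N$ of order $3/2$. If $N>0$, we rescale at an angle where the norm is nearly attained, as in Simon's proof of the Schauder estimates \cite{Si}, and restrict to a surface in $X$. The restriction to a surface is what makes $b_0$ independent of the dimension. The CAT(-1) inequality for small parallelograms in $Y$ then becomes a linear transport equation, for which we prove a Liouville theorem. The device of turning a parallelogram inequality into an identity by applying it twice is taken from Korevaar and Schoen \cite{KS}.

\section{Visual metrics, Moebius maps and geodesic conjugacies}

The facts in this section can be found in \cite{Bo95}, \cite{B15}, \cite{B24} unless another reference is given.

In a proper CAT(-1) space, $\rho_x(\xi,\xi')=e^{-(\xi|\xi')_x}$ is a metric on the boundary. It is at most $1$, with equality exactly when $x$ lies on the geodesic $(\xi,\xi')$. The Busemann function $B(x,x',\xi)=\lim_{a\to\xi}(d(x,a)-d(x',a))$ is at most $d(x,x')$, with equality exactly when $x'\in[x,\xi)$, and
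\begin{equation}\label{gromov}
2(\xi|\xi')_{x'}-2(\xi|\xi')_x=B(x',x,\xi)+B(x',x,\xi').
\end{equation}
The functions $\cosh d(\cdot,x)$ and $e^{B(\cdot,x,\xi)}$ are $\mathcal F(-1)$-convex \cite{AB}: on any geodesic segment they lie below the solution of $g''=g$ with the same end values.

Let $X$ be a complete, simply connected manifold with $-b^2\le K\le-1$. The function $B(\cdot,x,\xi)$ is $C^2$, its gradient is minus the unit vector pointing to $\xi$, and orthogonally to the gradient its Hessian has eigenvalues in $[1,b]$, see \cite{HI}. If $\theta$ is the angle at $x$ between $\xi$ and $\xi'$, then
\begin{equation}\label{angle}
\rho_x(\xi,\xi')^b\le\sin(\theta/2)\le\rho_x(\xi,\xi').
\end{equation}
We write $\log_x=\exp_x^{-1}$, and $\Pi$ for parallel transport along the geodesic segment between the base points concerned. For a tangent vector $W\ne0$, the geodesic $\gamma_W$ has endpoints $W^\pm$. We put $s(W,W')=\sin\angle(W,W')$, which satisfies the triangle inequality.

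Let $Y$ be a proper, geodesically complete CAT(-1) space, and identify $\partial X$ with $\partial Y$ by a Moebius homeomorphism $f$. There is a continuous function $u(x,y,\xi)=\log\frac{d\rho_x}{d\rho_y}(\xi)$ on $X\times Y\times\partial X$ with
\begin{align}
u(x,y,\xi)+u(x,y,\xi')&=2(\xi|\xi')_y-2(\xi|\xi')_x\qquad(\xi\ne\xi'),\label{mvt}\\
u(x,y,\xi)-u(x',y',\xi)&=B(y,y',\xi)-B(x,x',\xi).\label{chain}
\end{align}
One has $\max_\xi u=-\min_\xi u$, and $\hat f(x)$ is the unique $y$ minimizing $\max_\xi u(x,y,\xi)$.

For $v\in T^1_xX$ let $y(v)$ be the point of the geodesic $(v^-,v^+)\subset Y$ at which $u(x,y(v),v^+)=0$. It depends continuously on $v$. By \eqref{mvt} also $u(x,y(v),v^-)=0$, so $y(-v)=y(v)$. By \eqref{chain}, $t\mapsto y(\gamma_v'(t))$ is a unit speed geodesic from $v^-$ to $v^+$, and every unit speed geodesic line of $Y$ arises in this way. This is the geodesic conjugacy induced by $f$.

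\section{The defect of a Moebius map}

From now until the last section, $b=1+\ep$, where $\ep>0$ is smaller than a suitable absolute constant. In this section $C$ and the constants in $O(\cdot)$ are absolute.

\begin{definition}
The defect of $f$ is the function $E(v,\xi)=u(x,y(v),\xi)$, for $v\in T^1_xX$ and $\xi\in\partial X$. For $0\ne W\in T_xX$ we put $E(v,W)=|W|E(v,W^+)$. We define
$$
N=\sup\{E(v,w)/s(v,w)^{3/2}:\ x\in X,\ v,w\in T^1_xX,\ w\ne\pm v\}.
$$
\end{definition}

We have $E(-v,\cdot)=E(v,\cdot)$ and $E(v,\pm v)=0$. By \eqref{mvt}, $E(v,w)+E(v,-w)\ge0$. One of $\rho_{y(v)}(\xi,v^\pm)$ is at least $1/2$, so \eqref{mvt} also gives $E(v,\xi)\le\log4$. Hence for unit vectors
$$
|E(v,w)|\le\log4,\qquad|E(v,w)|\le Ns(v,w)^{3/2}.
$$

\begin{lemma}\label{flow}
Let $v,w\in T^1_xX$ and $s=s(v,w)$.

\noindent(1) We have $N<\infty$ and $E(v,w)\le\frac14Ns^{3/2}+C\ep s^2$. In particular $N\le C\ep$.

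\noindent(2) For $|t|\le1$ and $0<l\le1$,
$$
|E(\gamma_v'(t),w^+)-E(v,w^+)|\le C|t|\,(Ns^{3/2}/l+\ep s^2l).
$$
\end{lemma}

\begin{pf}
Let $\xi=w^+$, let $\theta(t)$ be the angle at $\gamma_v(t)$ between $v^+$ and $\xi$, and let $T=\tan(\theta/2)$. We may assume $0<\theta(0)\le\pi/2$, so $T(0)\le s$. Put
$$
G_X(t)=2(\xi|v^-)_{\gamma_v(t)},\quad G_Y(t)=2(\xi|v^-)_{y(\gamma_v'(t))},
$$
and $m_X=e^{G_X}-1$, $m_Y=e^{G_Y}-1$. By \eqref{mvt}, $E(t):=E(\gamma_v'(t),\xi)=G_Y-G_X$.

By \eqref{gromov}, $e^{G_Y-t}$ is $\mathcal F(-1)$-convex, which means that $m_Y$ is a convex function of $\sigma=e^{2t}$. It tends to $0$ with $\sigma$, because $y(\gamma_v'(t))$ approaches the geodesic $(v^-,\xi)$ as $t\to-\infty$. So $e^{-2t}m_Y(t)$ is nondecreasing.

In $X$ we have $G_X'=1-\cos\theta$ and $\sin^2\theta\le G_X''\le b\sin^2\theta$. Thus $\sin\theta\le\theta'\le b\sin\theta$, $T\le T'\le bT$, and
\begin{equation}\label{second}
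\frac{d^2m_X}{d\sigma^2}=\frac{e^{G_X}}{4\sigma^2}(G_X''-\sin^2\theta)\le\frac{\ep\,e^{G_X}\sin^2\theta}{4\sigma^2}.
\end{equation}
By \eqref{angle}, $e^{-bG_X}\le\cos^2(\theta/2)\le e^{-G_X}$. Hence $m_X\le T^2$ and
$$
m_X'(t)=2e^{G_X}\sin^2(\theta/2)\le2e^{G_X}(1-e^{-bG_X})\le2b\,m_X(t).
$$

(1) At the time $t\ge0$ when $T=1$ we have $1+m_Y=e^E(1+m_X)\le8$. Therefore $E(0)\le m_Y(0)\le7e^{-2t}\le7T(0)^{2/b}$, and $N\le7$. The difference $\Delta=m_Y-m_X=(1+m_X)(e^E-1)$ satisfies
$$
|\Delta|\le3(1+T^2)N\sin^{3/2}\theta\le9NT^{3/2}.
$$
So for every $t\ge0$,
$$
\Delta(0)\le e^{-2t}\Delta(t)+(e^{2\ep t}-1)m_X(0)\le9Ne^{(3b/2-2)t}s^{3/2}+(e^{2\ep t}-1)s^2.
$$
Take $t=20$, and note that $E(0)\le\Delta(0)$ if $E(0)\ge0$.

(2) For $|t|\le2$ we have $T\le Cs$ and $|\Delta|\le CNs^{3/2}$, and by \eqref{second} the function $\Delta+C\ep s^2\sigma^2$ is convex in $\sigma$. Comparing its one-sided derivatives with difference quotients of step $l/10$ shows that $\Delta$ is $C(Ns^{3/2}/l+\ep s^2l)$-Lipschitz for $|t|\le1$. The same then holds for $E$, since $e^E=1+\Delta/(1+m_X)$.
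\end{pf}

Next we show that $E(v,\cdot)$ is close to a linear form near every direction, and not only near $v$. Given $\vt\ge N^2$, we write $j=N\vt^{1/2}$.

\begin{lemma}\label{base}
Let $v,w\in T^1_xX$ with $s(v,w)\le\vt$. Let $\bar v\in T^1_{\bar x}X$ satisfy $y(\bar v)=y(v)$ and $\bar v^+=w^+$. Then $Z=\log_x\bar x$ has norm at most $Cj$, and for all $e\in T^1_xX$,
$$
E(v,e)=E(\bar v,e^+)-\langle Z,e\rangle+O(j^2),\qquad|E(\bar v,e^+)|\le C(Ns(w,e)^{3/2}+j^2).
$$
\end{lemma}

\begin{pf}
We may assume $\vt\le1$. By \eqref{chain}, $E(v,\xi)-E(\bar v,\xi)=B(\bar x,x,\xi)$ for all $\xi$, so $d=|Z|\le2N$. The bound on the Hessians of Busemann functions gives
$$
|B(\bar x,x,e^+)+\langle Z,e\rangle|\le d^2,\qquad|E(\bar v,e^+)|\le N(s(w,e)+3d)^{3/2}.
$$
Let $\vt'=\max(\vt,2d)\le1$. Tilting $\pm v$ towards $Z$, we find $e$ with $s(v,e)\le\vt'$ and $\langle Z,e\rangle\ge\vt'd$. Then $\vt'd\le CN\vt'^{3/2}+\frac12\vt'd$, so $d\le CN\vt'^{1/2}$. Thus either $d\le Cj$ or $d\le CN^2\le Cj$. The remaining assertions follow, as $Nj^{3/2}\le j^2$.
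\end{pf}

Such a $\bar v$ always exists, because the ray $[y(v),w^+)$ extends to a line in $Y$. So if $s(v,w)\le\vt$, there is $Z\in T_xX$ with $|Z|\le Cj$ and
\begin{equation}\label{expand}
|E(v,W)+\langle Z,W\rangle|\le C|W|\,(Ns(w,W)^{3/2}+j^2)\qquad\text{for all }W\ne0.
\end{equation}
Since $|W'|s(W,W')\le|W-W'|$, it follows that whenever $s(v,W),s(v,W')\le\vt$,
\begin{equation}\label{lip}
|E(v,W)\mp E(v,\pm W')|\le Cj|W-W'|+Cj^2(|W|+|W'|).
\end{equation}

\begin{lemma}\label{two}
Let $v\in T^1_xX$, $v'\in T^1_{x'}X$, $W=\log_xx'$, $W'=\log_{x'}x$. Suppose that $s(v,W),s(v',W')\le\vt\le1$, and that $\ell=d(x,x')>0$ is at least $N\vt^{-1/2}$ and at most a small absolute constant. Then:

\noindent(1) $\ell\,\big(d(y(v),y(v'))-\ell\big)=E(v,W)+E(v',W')+O(j^2)$.

\noindent(2) There is $Z\in T_xX$ such that for $0<l\le1$ and all $w\in T^1_xX$ with $s(v,w)\le\vt$,
$$
|E(v,w)-E(v',\Pi w)-\langle Z,w\rangle|\le C\ell\,(j\vt/l+\ep\vt^2l)+Cj^2.
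$$
\end{lemma}

\begin{pf}
(1) Let $y=y(v)$, $y'=y(v')$. The distance $d(y,y')$ is the maximum over $\xi$ of
$$
B(y,y',\xi)=B(x,x',\xi)+E(v,\xi)-E(v',\xi).
$$
Let $\beta$ be the angle at $x$ between $W^+$ and $\xi$. The angle between these points at $x'$ is at most $C\beta$. By convexity $B(x,x',\xi)\le\ell\cos\beta\le\ell-\ell\beta^2/5$, with equality for $\beta=0$. By \eqref{expand},
$$
E(v,\xi)-E(v',\xi)=\ell^{-1}(E(v,W)+E(v',W'))+O(j\beta+N\beta^{3/2}+j^2).
$$
Comparing a maximum point $\xi=\zeta$ with $\xi=W^+$ gives $\ell\beta^2\le C(j\beta+N\beta^{3/2}+j^2)$ at $\zeta$. As $N^2/\ell^2\le j/\ell\le\vt$, we get $\beta\le Cj/\ell\le C\vt$ there. The error term is then $O(j^2/\ell)$ at both points, which proves (1).

(2) The point $y'$ lies on $[y,\zeta)$. Choose $\bar v$ with $y(\bar v)=y$ and $\bar v^+=\zeta$, and let $\bar v'=\gamma_{\bar v}'(t)$ with $t=d(y,y')\le C\ell$. Then $y(\bar v')=y'$. Lemma \ref{base} applies to $(v,\bar v)$ and to $(v',\bar v')$, with $C\vt$ in place of $\vt$. If $w'\in T^1_{x'}X$ points to $w^+$, it gives vectors $Z_1,Z_2$ of norm $O(j)$, independent of $w$, with
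$$
E(v,w)-E(v',w')=E(\bar v,w^+)-E(\bar v',w^+)-\langle Z_1,w\rangle+\langle Z_2,w'\rangle+O(j^2).
$$
Estimate the first difference on the right by Lemma \ref{flow}(2), in which $s\le C(\vt+j)\le C\vt$. The Hessian bound gives $|w'-\Pi w|\le C\ell\vt$, so by \eqref{lip} replacing $w'$ by $\Pi w$ costs $O(\ell j\vt+j^2)$.
\end{pf}

\section{Almost totally geodesic surfaces}

For $0<r\le1$ the metric $g_r=\cosh^2(rz_2)dz_1^2+r^2dz_2^2$ on $\R^2$ is the hyperbolic plane in stretched Fermi coordinates. Put $D_za=(\cosh(rz_2)a_1,ra_2)$, so that $|a|_{g_r}=|D_za|$. The Christoffel symbol of $g_r$ is the symmetric bilinear map
$$
\Gamma_z(a,a)=\big(2r\tanh(rz_2)a_1a_2,\ -r^{-1}\sinh(rz_2)\cosh(rz_2)a_1^2\big).
$$
It extends smoothly to $r=0$, where it equals $(0,-z_2a_1^2)$. Its first component is $O(r^2)$ on compact sets, together with its $z$-derivatives.

We need a surface in $X$ which imitates this model to second order. The second derivatives of the Fermi coordinates of $X$ involve derivatives of the curvature, so we smooth them, one scale at a time. Put $\eta=\ep^{1/8}$.

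\begin{prop}\label{surface}
Let $v,\nu\in T_xX$ be orthonormal, $0<r\le1$ and $0<\tau\le\eta^3$. There are a continuous map $\Psi:\R^2\to X$ with $\Psi(0)=x$ and a continuous family of linear maps $L_z:\R^2\to T_{\Psi(z)}X$ with the following properties. If $|z|\le R$ and $\ep$ is small in terms of $R$, then:

\noindent(1) $L_z=I_zD_z+O(\eta r)$ for a linear isometric embedding $I_z$, and $I_0a=a_1v+a_2\nu$.

\noindent(2) For $|a|\le\tau^{19/20}$,
$$
\log_{\Psi(z)}\Psi(z+a)=L_z\big(a+\tfrac12\Gamma_z(a,a)\big)+O\big(\eta r(|a|^2+\tau^2)\big).
$$
The implied constants depend only on $R$.
\end{prop}

We first record a comparison estimate. By Hessian comparison, the vector field $V(x)=\log_xx''$ satisfies
\begin{equation}\label{hess}
|\nabla_eV+e|\le C|V|\,|e\wedge V|\qquad\text{where }|V|\le1.
\end{equation}
Let $c:[0,1]\to X$ be piecewise $C^1$, and let $\dot c$ be its velocity transported along $c$ to $c(0)$. Suppose that $|\dot c|\le\ell\le1$ and that $\dot c$ stays within $O(r\ell)$ of a fixed line through $0$. Integrate \eqref{hess} along $c$, with $x''=c(1)$. By Gronwall's inequality $V$ stays within $O(r\ell)$ of the same line, so $|\dot c\wedge V|=O(r\ell^2)$ and
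\begin{equation}\label{develop}
\log_{c(0)}c(1)=\int_0^1\dot c\,dt+O(r\ell^3).
\end{equation}
In particular, if $\log_xx'$ and $\log_xx''$ have length $O(\ell)$ and lie within $O(r\ell)$ of a line through $0$, with $\ell$ small, then the broken geodesic $x'xx''$ gives
\begin{equation}\label{change}
\log_{x'}x''=\Pi(\log_xx''-\log_xx')+O(r\ell^3).
\end{equation}

\begin{pf}[Proof of Proposition \ref{surface}]
Say that $\Psi$ is {\it $(\ell,\sigma)$-good} at $z$ if there are a polynomial $Q_z(a)=L_za+\frac12S_z(a,a)$ and a linear isometric embedding $I_z$ such that
\begin{gather*}
|\log_{\Psi(z)}\Psi(z+a)-Q_z(a)|\le r\ell^{5/2}\quad\text{for }|a|\le4\ell,\\
\|L_z-I_zD_z\|+\|S_z-I_zD_z\Gamma_z\|\le\sigma r.
\end{gather*}

Start with $\Psi_0(z)=\exp_{\gamma_v(z_1)}(rz_2\Pi\nu)$. Trivialize $\Psi_0^*TX$ by parallel transport along $\gamma_v$ and then along the lines $z_1=$ const, and let $I_z$ be given by the transported pair $v,\nu$. By polarization, the curvature tensor of $X$ is within $O(\ep)$ of that of hyperbolic space as a multilinear map, with an absolute constant. The field $\partial_1\Psi_0$ is a Jacobi field along the lines $z_1=$ const. The connection form is the integral along these lines of the curvature evaluated on $\partial_2\Psi_0,\partial_1\Psi_0$. Hence $d\Psi_0$ and the connection form are within $O(\ep r)$ of their values in hyperbolic space. For $c(t)=\Psi_0(z+ta)$ this gives
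$$
\dot c(t)=I_zD_z(a+t\Gamma_z(a,a))+O(\ep r|a|+r|a|^3).
$$
By \eqref{develop}, $\Psi_0$ is $(\eta^2,0)$-good for $|z|\le R+1$ if $\ep$ is small.

Fix smooth functions $\varphi,\chi$ supported in the unit disc, where $\chi(0)=1$ and $\varphi$ has integral $1$ and vanishing moments of orders $1$ and $2$. With $\varphi_\ell=\ell^{-2}\varphi(\cdot/\ell)$, define for vector-valued $\Theta$
$$
\SSS\Theta(z)=\varphi_\ell*\Theta(z)+\chi(z/\ell)\big(\Theta(0)-\varphi_\ell*\Theta(0)\big).
$$
This operator fixes polynomials of degree at most two and preserves the value at $0$. The derivatives of $\SSS\Theta$ of order $k\le3$ at $z$ are at most $C\ell^{-k}\sup_{B(z,2\ell)}|\Theta|$, with $C$ absolute. Given $\Psi$, put
$$
\Theta_z=\log_{\Psi(z)}\circ\Psi,\qquad\Psi'(z)=\exp_{\Psi(z)}\big(\SSS\Theta_z(z)\big).
$$
Then $\Psi'(0)=\Psi(0)$.

Suppose that $\Psi$ is $(\ell,\sigma)$-good on $B(z,\ell)$, with $\sigma\le1$. Then $d(\Psi,\Psi')=O(r\ell^{5/2})$ on this disc, and \eqref{change} applies to all the points below. For $|a|\le\ell$ it gives $\Theta_{z+a}=\Pi(\Theta_z-\Theta_z(z+a))+O(r\ell^3)$ on $B(z+a,2\ell)$. Applying $\SSS$ and using \eqref{change} twice more, we get
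\begin{align*}
\log_{\Psi(z)}\Psi'(z+a)&=\SSS\Theta_z(z+a)+O(r\ell^3),\\
\log_{\Psi'(z)}\Psi'(z+a)&=\Pi\big(\SSS\Theta_z(z+a)-\SSS\Theta_z(z)\big)+O(r\ell^3).
\end{align*}
Let $Q_z'$ be the second order Taylor polynomial in $a$ of the main term in the last line, and let $I_z'=\Pi I_z$. The derivatives of order $k\le3$ of $\SSS\Theta_z(z+\cdot)-Q_z$ are at most $Cr\ell^{5/2-k}$. So for $|a|\le4\mu\ell\le\ell$, the polynomial $Q_z'$ approximates $\log_{\Psi'(z)}\Psi'(z+a)$ with error $C\mu^3r\ell^{5/2}+O(r\ell^3)$, where $C$ is absolute. This is at most $r(\mu\ell)^{5/2}$ if $\mu$ is a small absolute constant and $\ell$ is small in terms of $R$. Thus $\Psi'$ is $(\mu\ell,\sigma+C\ell^{1/2})$-good at $z$.

Iterate, starting from $\ell=\eta^2$, and stop at the last scale $\ell\ge\tau^{19/20}$. The maps $\Psi,L_z$ so obtained are continuous and do not depend on $R$. The radius of the good disc decreases by $O(\eta^2)$ in total, and $\sigma=O(\eta)$ throughout. Finally $S_z=L_z\Gamma_z+O(\eta r)$ and $\ell^{5/2}=O(\tau^{19/8})=O(\eta\tau^2)$.
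\end{pf}

\section{A transport equation in the plane}

A function $U(z,p)$ of $z\in\R^2$ and $p\in\R$ will be identified with the odd homogeneous function $U(z,W)=W_1U(z,W_2/W_1)$, defined for $W_1\ne0$. We write
$$
\langle p\rangle=1+|p|,\qquad\TT=\partial_{z_1}+p\,\partial_{z_2},\qquad\psi_k(p)=(p+i)^{-k}.
$$
For $k\ge3$, affine functions have integral zero against $\psi_k$. Conversely:

\begin{lemma}\label{affine}
If $h:\R\to\R$ is continuous, $h=O(\langle p\rangle^{3/2})$, and $\int h\psi_k\,dp=0$ for all large $k$, then $h$ is affine.
\end{lemma}

\begin{pf}
Fix a large $k$. The function $\zeta\mapsto\int h(p)(p-\zeta)^{-k}dp$ vanishes to infinite order at $-i$. So it vanishes in the lower half-plane, and by conjugation in the upper one. Its jump across $\R$ is a nonzero multiple of the distribution $h^{(k-1)}$. Thus $h$ is a polynomial, and its growth makes it affine.
\end{pf}

The kernel in the next proof is a regularized form of the Cauchy kernel used in planar tomography by Arbuzov, Bukhgeim and Kazantsev \cite{ABK}.

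\begin{lemma}\label{holder}
Let $m\ge2$ and $k\ge m+5$. For $|z|\le2R$, let $U(z,p)$ be smooth in $z$ and locally Lipschitz in $p$, with $|U|+|\partial_pU|\le\langle p\rangle^m$ and with $\langle p\rangle^{-m}\nabla_zU$ bounded. Suppose that for each $z$ the function $\TT U(z,\cdot)$ is within $e\langle p\rangle^m$ of a polynomial of degree at most two. Then $A(z)=\int U(z,p)\psi_k(p)\,dp$ satisfies
$$
|A(z)-A(0)|\le C_{m,k}\,(|z|/R+eR)^{1/4}\qquad(|z|\le R).
$$
\end{lemma}

\begin{pf}
By scaling take $R=1$. Let $\chi$ be a cutoff supported in the unit disc and equal to $1$ for $|z|\le1/2$. Fix $|z_0|\le1/4$ and $0<\mu\le1$. With $q=z-z_0$ and $W=(1,p)$, put
$$
D=(q_1p-q_2)+i\mu|q|\,(q\cdot W)=|q||W|(\sin\theta+i\mu|q|\cos\theta),
$$
where $\theta$ is the angle from $q$ to $W$. Direct computation gives
\begin{gather*}
\int_{|z|\le1}\frac{dz}{|D|}\le C\log\frac2\mu,\qquad\int_0^{2\pi}\frac{\cos\theta\,d\theta}{\sin\theta+i\lambda\cos\theta}=\frac{-2\pi i}{1+\lambda}\quad(\lambda>0),\\
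\TT D=i\mu\Big(|q||W|^2+\frac{(q\cdot W)^2}{|q|}\Big),\qquad\frac1{D^2}=-\frac1{|q|^2}\,\partial_p\frac{q\cdot W}D.
\end{gather*}
Integrate $\psi_k\TT(\chi U/D)$ over $\{|q|>t\}\times\R$, use the divergence theorem in $z$, and let $t\to0$. We obtain
$$
2\pi iA(z_0)=\int\Big(\int\psi_k\Big[\frac{U\,\TT\chi}D+\frac{\chi\,\TT U}D-\frac{\chi U\,\TT D}{D^2}\Big]dp\Big)dz.
$$

The first of the three terms is $C\mu^{-2}$-Lipschitz in $z_0$, since $|D|\ge\mu|W|/16$ on the support of $\nabla\chi$. For $q\ne0$ the only zero of $p\mapsto D$ lies in the lower half-plane, so $\psi_k/D$ has integral zero against quadratic polynomials. The second term is therefore at most $Ce\log(2/\mu)$. In the third term we integrate by parts in $p$, using the formula for $D^{-2}$. The inner integral is then at most $C\mu\int\langle p\rangle^{m+3-k}|D|^{-1}dp$, so this term is at most $C\mu\log(2/\mu)$. Thus
$$
|A(z_0)-A(0)|\le C|z_0|\mu^{-2}+C(e+\mu)\log(2/\mu).
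$$
If $0<|z_0|+e\le1/4$, take $\mu=(|z_0|+e)^{1/3}$. In the remaining cases the lemma holds because $A$ is bounded.
\end{pf}

Let $\mathbf X=W\cdot\nabla_z-\Gamma_z(W,W)\cdot\nabla_W$ be the geodesic spray of $\Gamma$.

\begin{prop}\label{liouville}
Let $0\le r\le1$, and let $U$ be real and measurable, with $U$ and $\partial_pU$ locally bounded. Suppose that $\mathbf XU$ is a quadratic form in $W$ whose coefficients are distributions in $z$. Suppose also that, for some constant $C$ and almost every $z$,
\begin{align*}
|U(z,W)-U(z,W')|&\le C|W-W'|_{g_r}&&\text{if }r>0,\\
|U(z,p+t)+U(z,p-t)-2U(z,p)|&\le C|t|^{3/2}&&\text{if }r=0.
\end{align*}
Then $U(z,p)$ is affine in $p$ for almost every $z$.
\end{prop}

\begin{pf}
We pass to coordinates $\zeta\in\Omega$ in which geodesics are straight. If $r>0$, identify $(\R^2,g_r)$ with the Klein disc $\Omega=\{|\zeta|<1\}$ and put $\lambda=1-|\zeta|^2$. In this case $U$ extends across $W_1=0$ as a Lipschitz function of $W$, and the equation persists. If $r=0$, put $\zeta=(\tanh z_1,z_2/\cosh z_1)$, $\Omega=\{|\zeta_1|<1\}$ and $\lambda=1-\zeta_1^2$.

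In both cases $V=\lambda^{-1}d\zeta(W)$ is constant along the orbits of $\mathbf X$, so $\mathbf X=\lambda V\cdot\nabla_\zeta$. Hence $\tilde U(\zeta,V)=U(z,W)$ satisfies
\begin{equation}\label{flat}
\partial_p^3\TT\tilde U=0
\end{equation}
on $\Omega\times\R$, where now $p=V_2/V_1$ and $\TT$ acts on $\zeta$. This equation is unchanged if we subtract from $\tilde U$ a linear form in $V$ with locally bounded coefficients.

If $r>0$, then $|W|_{g_r}^2=\lambda|V|^2+(\zeta\cdot V)^2\le|V|^2$. Subtract the value of $\tilde U(\zeta,\cdot)$ on the orthogonal projection of $V$ to $\R\zeta$. What remains is uniformly Lipschitz in $V$ and is $O(\lambda^{1/2}|V|)$.

If $r=0$, the bound on second differences makes the derivative of $U(z,\cdot)$ uniformly $1/2$-H\"older. Also $p=\lambda^{-1/2}W_2/W_1-z_2\sinh z_1$. Subtract the first order Taylor polynomial of $\tilde U$ at $p=0$. What remains is $O(\lambda^{3/4}|p|^{3/2})$, with derivative $O(|p|^{1/2})$.

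So in both cases we may assume $|\tilde U|\le C\lambda^{1/2}\langle p\rangle^{3/2}$ and $|\partial_p\tilde U|\le C\langle p\rangle$. Extend $\tilde U$ by zero outside $\Omega$. Cutting $\tilde U$ off at distance $t$ from $\partial\Omega$ adds to $\TT\tilde U$ a term which is $O(t^{1/2})$ in $L^1_{loc}$, so \eqref{flat} holds on $\R^2\times\R$. Mollify in $\zeta$ and apply Lemma \ref{holder} with $e=0$ and $R\to\infty$. For each $k\ge7$, every mollification of $\int\tilde U\psi_k\,dp$ is constant, and hence zero. Now apply Lemma \ref{affine}.
\end{pf}

\section{Rescaling the defect}

The aim of this section is the following proposition.

\begin{prop}\label{zero}
If $\ep$ is smaller than some absolute constant, then $N=0$.
\end{prop}

Suppose instead that there is a sequence of triples $(X,Y,f)$, of arbitrary dimensions, with $\ep\to0$ and $N>0$. We omit the index, and limits are taken along this sequence or a subsequence.

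Choose $v,w\in T^1_xX$, at an angle $\theta\in(0,\pi/2-\theta_0]$, such that
$$
E(v,w)\ge\tfrac12N\sin^{3/2}\theta.
$$
Here $\theta_0>0$ is absolute. To do so, first achieve the factor $3/4$ with $\theta\le\pi/2$. If $\theta>\pi/2-\theta_0$, turn $w$ towards $v$ through the angle $\theta_0$. By \eqref{lip} this changes $E$ by at most $CN(\theta_0+N)$. Write $w=v\cos\theta+\nu\sin\theta$ with $\nu\perp v$, and put
$$
r=\sin\theta,\qquad\kappa=Nr^{-1/2},\qquad\delta=Nr^{3/2}=\kappa r^2,\qquad\tau=(\kappa/\eta)^{1/2}.
$$
Lemma \ref{flow}(1) gives $\kappa\le C\ep$, so eventually $\tau\le\eta^3$. Let $\Psi,L_z$ be given by Proposition \ref{surface}. Put $v_0=v$, and $v_z=L_z(1,0)/|L_z(1,0)|$ for $z\ne0$.

From now on $z$ ranges over a fixed but arbitrary disc. Constants may depend on this disc, and statements hold far enough along the sequence. The letter $m$ denotes absolute exponents.

Let $U(z,p)$ be the average of $\delta^{-1}E(v_z,L_z(1,p'))$ over $|p'-p|\le\kappa$. Consider $W$ with $1/10\le|W_1|\le10$ and $|W_2|=O(P)$, where $P\ge1$. Then $s(v_z,L_zW)\le\vt:=\min(1,CrP)$. We may take $\vt\ge r$, and then $N\vt^{-1/2}\le\kappa$ and $j\le C\kappa rP^{1/2}$. So \eqref{lip} gives
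\begin{equation}\label{bound}
|U|+|\partial_pU|\le C\langle p\rangle^2,
\end{equation}
and, for $W$ as above,
\begin{equation}\label{EU}
\delta^{-1}E(v_z,V)=U(z,W)+O(P^2(\sigma+\kappa))\quad\text{if }|V-L_zW|\le\sigma r,\ \sigma\le\tfrac1{100}.
\end{equation}

\subsection{Parallelograms}

Call a pair $a,a'\in\R^2$ {\it admissible} if $(a_1,a_1')$ is $(2,1)$ or $(3,1)$, and put $P=1+|a_2|+|a_2'|$. For distinct $c,c'\in\{\pm a,\pm a'\}$ define
$$
z_c=z+\tau c-\tfrac12\tau^2\Gamma_z(c,c),\qquad W_{cc'}=c'-c-\tau\Gamma_z(c,c'-c).
$$
Let $\varsigma_{cc'}=-1$ on the diagonals $c'=-c$, and $\varsigma_{cc'}=1$ on the sides.

\begin{lemma}\label{para}
For admissible pairs with $P\le\tau^{-1/100}$,
\begin{equation}\label{ineq}
\sum_{c\ne c'}\varsigma_{cc'}\,U(z_c,W_{cc'})\ge-C\eta\tau P^m,
\end{equation}
where the sum is over ordered pairs.
\end{lemma}

\begin{pf}
Let $x_c=\Psi(z_c)$ and $y_c=y(v_{z_c})$. Since $L_z\Gamma$ and $L_z\nabla\Gamma$ are $O(r)$ and $\tau\le\eta$, Proposition \ref{surface} gives
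\begin{equation}\label{logs}
\begin{split}
\log_{\Psi(z)}x_c&=\tau L_zc+O(\eta r\tau^2P^3),\\
\log_{x_c}x_{c'}&=\tau L_{z_c}W_{cc'}+O(\eta r\tau^2P^3).
\end{split}
\end{equation}
The lengths $\ell_{cc'}=d(x_c,x_{c'})$ lie between $\tau/2$ and $C\tau P$. Put $\Delta_{cc'}=d(y_c,y_{c'})-\ell_{cc'}$. By Lemma \ref{two}(1), \eqref{EU} and $\kappa=\eta\tau^2$,
\begin{equation}\label{edge}
\ell_{cc'}\Delta_{cc'}=\delta\tau\big(U(z_c,W_{cc'})+U(z_{c'},W_{c'c})\big)+O(\delta\eta\tau^2P^m).
\end{equation}
In particular $\Delta_{cc'}=O(\delta P^m)$.

For a quadrilateral with sides $\ell_1,\dots,\ell_4$ and diagonals $\ell_5,\ell_6$, let
$$
\Phi(\ell)=\sum_{i=1}^4\cosh\ell_i-4\cosh(\ell_5/2)\cosh(\ell_6/2).
$$
If $g$ is the hyperbolic cosine of the distance from a point of $Y$ along a segment parametrized by $[-h,h]$, then $g(h)+g(-h)\ge2g(0)\cosh h$. Apply this to the diagonal $[y_a,y_{-a}]$ and the points $y_{\pm a'}$, and then to the other diagonal and the midpoint of the first. The result is $\Phi(\ell+\Delta)\ge0$.

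We make the same three steps in $X$, in the opposite direction. By \eqref{logs} and \eqref{change}, the midpoints of both diagonals are within $O(\eta r\tau^2P^3)$ of $\Psi(z)$. For $g=\cosh d(x',\gamma)$, Hessian comparison gives $g''-g\le C\ep|\gamma'\wedge\log_\gamma x'|^2$ at distances at most $1$. In each of the three steps $|\gamma'\wedge\log_\gamma x'|=O(r\tau P^2)$. Indeed this holds at an endpoint of the diagonal by \eqref{change}, and then along it by \eqref{hess}. Hence
$$
g(h)+g(-h)\le2g(0)\cosh h+C\ep r^2\tau^4P^m,
$$
and so
$$
\Phi(\ell)\le C(\ep+\eta^2)r^2\tau^4P^m\le C\delta\eta\tau^2P^m.
$$
Finally, by Taylor's formula,
$$
\Phi(\ell+\Delta)-\Phi(\ell)=\sum_{\{c,c'\}}\varsigma_{cc'}\ell_{cc'}\Delta_{cc'}+O((\tau^3\delta+\delta^2)P^m).
$$
Both $\tau^3$ and $\delta$ are at most $\eta\tau^2$. Insert \eqref{edge} and divide by $\delta\tau$.
\end{pf}

For a function $H(W)=W_1^2h(W_2/W_1)$, write
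$$
\Box H(a,a')=H(a+a')+H(a-a')-2H(a)-2H(a').
$$
Then $\Box H(a+a',a-a')=-2\Box H(a,a')$. So an upper bound for $\Box H$ on admissible pairs gives a two-sided bound for
\begin{equation}\label{box}
\Box H((2,q),(1,p))=9h\Big(\frac{q+p}3\Big)+h(q-p)-8h\Big(\frac q2\Big)-2h(p).
\end{equation}
Taking successive differences in $(q,p)$ along $(-t,t)$, $(t,t)$ and $(0,t)$ removes the first three terms. What is left is $-2$ times the third difference of $h$ with step $t$.

\subsection{The weak limit}

Pass to a subsequence such that $r\to r_\infty\in[0,1]$ and $U(\cdot,p)\to U_\infty(\cdot,p)$ weak-$*$ on every disc, for every $p$. This is possible by \eqref{bound}. Then $\partial_pU\to\partial_pU_\infty$ weak-$*$ on compact subsets of $\R^2\times\R$.

\begin{lemma}\label{weak}
For almost every $z$, the function $U_\infty(z,p)$ is affine in $p$.
\end{lemma}

\begin{pf}
We check the hypotheses of Proposition \ref{liouville} with parameter $r_\infty$. If $r_\infty>0$, then \eqref{lip} with $\vt=1$ gives in the limit the Lipschitz constant $Cr_\infty^{-3/2}$. If $r_\infty=0$, then \eqref{expand} with $w$ parallel to $L_z(1,p)$ bounds the second differences of $U$ by $C|t|^{3/2}+o(1)$. In both cases $C$ is absolute, and the bound passes to the weak limit. So it holds on the whole plane.

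Let $\varphi(z)\ge0$ be a test function, and put
$$
H(W)=\langle\mathbf XU_\infty(\cdot,W),\varphi\rangle=-\int\big(U_\infty\,W\cdot\nabla\varphi+\varphi\,\Gamma_z(W,W)\cdot\nabla_WU_\infty\big)dz.
$$
Integrate \eqref{ineq} against $\tau^{-1}\varphi(z)$ times a nonnegative test function of $(a_2,a_2')$. With $W=c'-c$ we have
\begin{gather*}
U(z_c,W_{cc'})=U(z_c,W)-\tau\int_0^1\Gamma_z(c,W)\cdot\nabla_WU\big(z_c,W-t\tau\Gamma_z(c,W)\big)dt,\\
\int\varphi(z)U(z_c,W)dz=\int(\varphi-\tau c\cdot\nabla\varphi)U(z,W)dz+O(\tau^2).
\end{gather*}
As $U$ is odd in $W$, the terms of order zero from $(c,c')$ and $(c',c)$ cancel. The other terms converge, since the arguments of $\nabla_WU$ are moved by smooth changes of variables tending to the identity. Together, $(c,c')$ and $(c',c)$ contribute $-\varsigma_{cc'}H(W)$ in the limit.

Hence $\Box H\le0$ for almost all admissible pairs. So \eqref{box} vanishes almost everywhere, and $H$ is a quadratic form. By linearity this holds for every test function $\varphi$, as required.
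\end{pf}

\subsection{Convergence at the origin}

It remains to pass from weak convergence to convergence at $z=0$. Fix a large $k$ and let $A(z)=\int U(z,p)\psi_k(p)\,dp$. Constants may now depend on $k$. By \eqref{bound} and Lemma \ref{weak}, $A$ is locally bounded and tends weakly to $0$. We treat separately the scales below and above $\tau$.

\begin{lemma}\label{small}
For each fixed $M\ge1$, we have $\sup_{|z|\le M\tau}|A(z)-A(0)|\to0$.
\end{lemma}

\begin{pf}
Let $z'=(2M\tau,0)$. It suffices to show that $A(z)-A(z')\to0$ for any choice of points $|z|\le M\tau$. Fix $P\ge1$, and allow constants to depend on $M$ and $P$. By Proposition \ref{surface}, Lemma \ref{two} applies to $v_z,v_{z'}$, with $\ell$ comparable to $\tau$ and $\vt=\min(1,CrP)$. Applying \eqref{change} to $\Psi(z),\Psi(z'),\Psi(z'+a)$ with $|a|=\tau$ gives $L_{z'}=\Pi L_z+O(r\tau)$.

Take $l=\min(1,\sqrt{\kappa/\ep})$ in Lemma \ref{two}(2), and recall that $\kappa\le C\ep$. Using \eqref{EU}, we see that on $|p|\le P$ the function $U(z,p)-U(z',p)$ differs from an affine function by
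$$
O\big(\tau/l+\tau\ep l/\kappa+\tau+\kappa\big)=O\big(\sqrt{\ep/\eta}+\tau+\kappa\big)\to0.
$$
By \eqref{bound}, every subsequence of these functions has a further subsequence converging locally uniformly, and the limit is affine. Dominated convergence gives $A(z)-A(z')\to0$.
\end{pf}

Let $\omega\ge0$ be a smooth radial function of integral $1$ supported in the unit disc. Put $\omega_\sigma=\sigma^{-2}\omega(\cdot/\sigma)$, $U_\sigma=\omega_\sigma*U$ and $A_\sigma=\omega_\sigma*A$, the convolutions being in $z$.

\begin{lemma}\label{middle}
If $\tau\le\sigma\le1$, $|z|\le1$ and $|z'-z|\le2\sigma$, then
$$
|A_\sigma(z')-A_\sigma(z)|\le C(\sigma+\tau/\sigma)^{1/8}.
$$
\end{lemma}

\begin{pf}
Put $e=1+\tau/\sigma^2$. Fix $|z_0|\le3$, and let $H(W)=W\cdot\nabla_zU_\sigma(z_0,W)$, so that $h=\TT U_\sigma(z_0,\cdot)$. We claim that $\Box H\le CeP^m$ for all admissible pairs.

If $P>\tau^{-1/100}$, this follows from $|\Box H|\le CP^3/\sigma\le CP^{103}$. Otherwise integrate \eqref{ineq} against $\omega_\sigma(z-z_0)$. By \eqref{bound}, replacing $W_{cc'}$ by $W=c'-c$ costs $O(\tau P^m)$. The map $z\mapsto z_c$ is within $O(\tau^2P^2)$ of the translation by $\tau c$ in the $C^1$ norm. Hence
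$$
\int\omega_\sigma(z-z_0)U(z_c,W)dz=U_\sigma(z_0,W)+\tau c\cdot\nabla_zU_\sigma(z_0,W)+O(\tau^2\sigma^{-2}P^m).
$$
Summing, and using that $U$ is odd in $W$, we get $-2\tau\Box H\ge-C\tau eP^m$. This proves the claim.

By \eqref{box}, the third differences of $h$ on $[-P,P]$ are $O(eP^m)$ for all $P\ge1$. Whitney's theorem \cite{Wh} says that a continuous function on an interval whose third differences are at most $\beta$ is within $C\beta$ of a polynomial of degree at most two. So $h=Q_P+O(eP^m)$ on $[-P,P]$ for such a polynomial $Q_P$. Now $Q_P-Q_1$ is $O(eP^m)$ on $[-1,1]$, and hence $O(eP^{m+2})$ on $[-P,P]$. Therefore $|h-Q_1|\le Ce\langle p\rangle^{m+2}$ on $\R$.

Apply Lemma \ref{holder} to $U_\sigma$ around $z$, with $R=\sqrt{\sigma/e}\le1$. If $2\sigma\le R$, it gives the bound $C(\sigma e)^{1/8}$, which is the assertion. If $2\sigma>R$, then $\sigma e>1/4$ and the assertion holds because $A$ is bounded.
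\end{pf}

\begin{pf}[Proof of Proposition \ref{zero}]
Fix $M\ge1$ and $0<\sigma<1/4$. Let $\sigma_i=2^iM\tau$, and choose $J$ with $\sigma\le\sigma_J<2\sigma$. Put
$$
\alpha_i=(\omega_{\sigma_i}*\cdots*\omega_{\sigma_0}*A)(0).
$$
Lemma \ref{small} gives $\alpha_0-A(0)\to0$. Since convolutions commute, Lemma \ref{middle} gives $|\alpha_{i+1}-\alpha_i|\le C(\sigma_i+\tau/\sigma_i)^{1/8}$ for $i<J$. Also $|\alpha_J|\le\sup_{|z|\le1}|A_{\sigma_J}(z)|$, which tends to $0$ by weak convergence. Summing two geometric series, we get
$$
\limsup|A(0)|\le C(\sigma^{1/8}+M^{-1/8}),
$$
with $C$ independent of $\sigma$ and $M$. Thus $A(0)\to0$, for every large $k$.

By \eqref{bound} we may assume that $U(0,\cdot)$ converges locally uniformly to a function $h$. Then $\int h\psi_k\,dp=0$ for all large $k$. By \eqref{EU},
$$
U(0,p)=\delta^{-1}E(v,v+rp\nu)+o(1)
$$
locally uniformly. The definition of $N$ now gives $|h(p)|\le|p|^{3/2}$. By Lemma \ref{affine}, $h$ is affine, so $h=0$. But at the points $p=1/\cos\theta$, which stay bounded, we have
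$$
\delta^{-1}E(v,v+rp\nu)=\frac{E(v,w)}{\delta\cos\theta}\ge\frac12.
$$
This is a contradiction.
\end{pf}

\section{Rigidity of the circumcenter extension}

\begin{pf}[Proof of Theorem \ref{main}]
Let $b_0=1+\ep$, with $\ep$ as in Proposition \ref{zero}. Then $u(x,y(v),\cdot)=0$ for all $v\in T^1_xX$. Since $\max_\xi u\ge0$ always, $y(v)$ is the minimizer $\hat f(x)$. By \eqref{chain}, $B(\hat f(x),\hat f(x'),\xi)=B(x,x',\xi)$. Taking the maximum over $\xi$ shows that $\hat f$ preserves distances. It maps each geodesic of $X$ onto the geodesic of $Y$ with the same endpoints, so its boundary map is $f$. It is onto because every point of $Y$ lies on a geodesic line.
\end{pf}

\begin{pf}[Proof of Corollary \ref{mls}]
An isomorphism preserving the marked length spectrum induces an equivariant Moebius homeomorphism between the boundaries of the universal covers, see \cite{O92} and \cite[Section 5]{B15}. Its circumcenter extension is equivariant, by uniqueness of the minimizer, and is an isometry by Theorem \ref{main}. It descends to the required isometry $M\to M'$.
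\end{pf}

The last proof is that of \cite{B24}, with the right angle used there replaced by the angle which appears in Jung's theorem.

\begin{pf}[Proof of Theorem \ref{allb}]
Let $y=\hat f(x)$ and $M=\max_\xi u(x,y,\xi)$. The unit vectors at $y$ pointing to maximum points of $u(x,y,\cdot)$ have $0$ in their convex hull. Otherwise some direction makes an acute angle with all of them, and by \eqref{chain} moving $y$ in that direction lowers the maximum. By Carath\'eodory's theorem, $0$ is a convex combination of at most $n+1$ of these vectors. Pairing this relation with the vector of largest weight, we find two of them with inner product at most $-1/n$.

Let $\xi_1,\xi_2$ be the corresponding boundary points, subtending the angles $2\alpha$ at $x$ and $2\beta$ at $y$. Then $\sin^2\beta\ge\frac{n+1}{2n}$. Let $\xi_i'$ be opposite to $\xi_i$ as seen from $y$. By \eqref{mvt} and $\min u=-M$, we have $u(x,y,\xi_i')=-M$, and $\xi_i'$ is also opposite to $\xi_i$ as seen from $x$. So $\xi_1',\xi_2'$ subtend the same angles as $\xi_1,\xi_2$, and
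$$
\rho_x(\xi_1,\xi_2)=e^M\rho_y(\xi_1,\xi_2),\qquad\rho_y(\xi_1',\xi_2')=e^M\rho_x(\xi_1',\xi_2').
$$
By \eqref{angle}, $(\sin\alpha)^{1/b}\ge e^M\sin\beta$ and $(\sin\beta)^{1/b}\ge e^M\sin\alpha$. Eliminating $\alpha$ gives
$$
M\le-\Big(1-\frac1b\Big)\log\sin\beta\le\frac12\Big(1-\frac1b\Big)\log\frac{2n}{n+1}.
$$
This bounds $|u(x,\hat f(x),\cdot)|$ for every $x$. Taking maxima over $\xi$ of the Busemann functions in \eqref{chain}, we conclude that $|d(\hat f(x),\hat f(x'))-d(x,x')|\le(1-\frac1b)\log\frac{2n}{n+1}$.
\end{pf}

\end{document}
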